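\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Aff}{\mathrm{Aff}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
We study spectral synthesis for real-analytic hypersurfaces $M\subset\R^n$ whose second fundamental form has variable rank, with maximum $r$. If $r\leq2$, every function in the Fourier algebra that vanishes on $M$ is locally a limit of test functions vanishing on $M$. This covers all analytic surfaces in $\R^3$. For each $r\geq3$ the statement fails for a nonsingular sextic. Moreover, $M$ is a set of spectral synthesis exactly when $r\leq1$. As a consequence, the bounded solutions of a real constant coefficient equation with nonsingular characteristic set are weak-$*$ limits of sums of plane wave solutions in dimension three, but not in general in dimension four. The proof uses a decomposition into plates adapted to an affine fibration.
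\end{abstract}

\title[Spectral synthesis and affine fibrations]{Spectral synthesis on analytic hypersurfaces and affine fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $A=\mathcal FL^1(\R^n)$ be the Fourier algebra and $PM=\mathcal FL^\infty(\R^n)$ its dual, the space of pseudomeasures. For compactly supported $T$ we put
\[
\hat T(\xi)=\langle T,e_\xi\rangle,\qquad e_\xi(z)=e^{i\xi\cdot z},\qquad \|T\|_{PM}=\|\hat T\|_\infty .
\]
Given a locally closed set $M\subset\R^n$, let $I(M)$ be the ideal of all $f\in A$ vanishing on $M$, and let $PM(M)$ be the space of pseudomeasures with compact support contained in $M$. We call $T\in PM(M)$ \emph{tangential} if it annihilates $I(M)\cap C_c^\infty$. Then $M$ is a set of \emph{spectral synthesis} if
\begin{equation}\label{syn}
\langle T,f\rangle=0\qquad\text{for all }f\in I(M)
\end{equation}
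holds for every $T\in PM(M)$. It is a set of \emph{smooth synthesis} if \eqref{syn} holds for every tangential $T$. For closed $M$ these are the usual notions, by the Hahn--Banach theorem. The first says that $I(M)$ is the only closed ideal with zero set $M$, and the second that $I(M)\cap C_c^\infty$ is dense in $I(M)$.

Schwartz \cite{Sch} found that the sphere in $\R^3$ fails spectral synthesis, because it carries a pseudomeasure involving a normal derivative. Smooth synthesis asserts that normal derivatives are the only obstruction. It was proved by Herz \cite{Her} for the circle, by Varopoulos \cite{Var} for spheres, and by Domar \cite{Dom71} for hypersurfaces with nonvanishing Gaussian curvature. M\"uller \cite{Mul} extended it to hypersurfaces of constant relative nullity, that is, with second fundamental form of constant rank. See also \cite{KM} for orbits of Lie groups. Some hypothesis is necessary, since Domar \cite{Dom77} constructed a $C^\infty$ plane curve for which synthesis fails.

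Constant rank is a strong restriction: a compact connected hypersurface without boundary has it only if it is strictly convex. The assumption is still present in the work on $L^p$ versions of the problem \cite{Guo,Puls,DI,Deo}. The natural remaining case is that of real-analytic hypersurfaces, where the rank may drop but Domar's example is excluded. Isolated degenerate points are easy to remove (Lemma \ref{removal}). To our knowledge, however, the problem has remained open even for analytic surfaces in $\R^3$ with curves of parabolic points.

In this paper we determine the dimensions and the ranks for which analyticity implies smooth synthesis. The main estimate is proved near points of the following kind.

\begin{definition}\label{fold}
Let $M$ be a $C^\infty$ hypersurface and $m\geq1$ an integer. We call $z_0\in M$ a \emph{fold point of order $m$} if there are affine coordinates $(x',v,y)\in\R^{d'}\times\R^{d''}\times\R$ centred at $z_0$, with $d'\geq0$ and $d''\geq1$, such that the following holds near $z_0$. The hypersurface is a graph $y=\varphi(x',v)$ with $\det\partial^2_{x'}\varphi\neq0$. With $s=\nabla_{x'}\varphi$, there is a smooth function $t$ on $M$, vanishing at $z_0$, such that $(s,t)$ is a submersion whose fibers are pieces of affine planes, and
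\[
\nabla_v\varphi=c(s)+t^mW(s,t)
\]
with $c,W$ smooth and $W\neq0$.
\end{definition}

Order $1$ corresponds to constant rank $d'+1$. A Whitney fold of the Gauss map is a fold point of order $2$, with $d''=1$.

\begin{theorem}\label{main}
Let $M\subset\R^n$ be a real-analytic hypersurface, and let $r$ be the maximal rank of its second fundamental form.
\begin{itemize}
\item[(i)] If $r\leq2$, then $M$ is a set of smooth synthesis, and $f_1f_2T=0$ for all $f_1,f_2\in I(M)$ and $T\in PM(M)$. In particular, this holds for every analytic surface in $\R^3$.
\item[(ii)] $M$ is a set of spectral synthesis if and only if $r\leq1$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{smooth}
A $C^\infty$ hypersurface whose points, with countably many exceptions, are fold points is a set of smooth synthesis.
\end{theorem}

For an open dense set of embeddings of a compact surface in $\R^3$, the only singularities of the Gauss map are folds and finitely many cusps \cite{BW}. Hence a generic compact $C^\infty$ surface in $\R^3$ is a set of smooth synthesis.

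The bound $r\leq2$ in Theorem \ref{main} is sharp in every dimension $n\geq4$. Let $3\leq r\leq n-1$, write $z=(x',x'',y)\in\R^r\times\R^{n-1-r}\times\R$, and consider
\begin{equation}\label{sextic}
M=\{P=0\},\qquad P(z)=y-y^2-(|x'|^2-1)^3 .
\end{equation}
At a critical point of $P$ we have $y=1/2$ and $|x'|\in\{0,1\}$, so $P\neq0$. Thus $M$ is nonsingular. It is the product of $\R^{n-1-r}$ with a hypersurface of $\R^{r+1}$ diffeomorphic to a sphere, so its maximal rank is $r$. It contains $\mathbb S^{r-1}\times\{0\}\times\{0\}$, which carries Schwartz's pseudomeasure
\[
\langle T,g\rangle=\frac{d}{d\rho}\Big|_{\rho=1}\int_{\mathbb S^{r-1}}g(\rho\theta,0,0)\,d\theta .
\]
Indeed $\hat T(\xi)=O((1+|\xi'|)^{(3-r)/2})$. A test function vanishing on $M$ is a smooth multiple of $P$, and $P(\rho\theta,0,0)=-(\rho^2-1)^3$. Hence $T$ is tangential. Now let
\[
f(z)=\zeta(z)\big(|x'|^2-1-(y-y^2)^{1/3}\big),
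\]
where the cube root is real and $\zeta\in C_c^\infty(\{|y|<1/2\})$ equals $1$ near $\supp T$. A smooth truncation of $y^{1/3}$ has Fourier transform $O(|\eta|^{-4/3})$, so $f\in A$. Clearly $f=0$ on $M$. Since $\hat T$ does not depend on $\xi_n$, the pairing $\langle T,f\rangle$ involves only the smooth function $f|_{y=0}$, and it equals $2|\mathbb S^{r-1}|\neq0$. So \emph{$M$ is not a set of smooth synthesis}. We have not seen this example in the literature. We do not attempt to decide which individual hypersurfaces with $r\geq3$ have smooth synthesis.

These results decide when Malgrange's theorem on approximation by exponential solutions \cite{Mal} has an analogue for bounded solutions. Put $D=-i\nabla$.

\begin{corollary}\label{pde}
Let $P$ be a real polynomial on $\R^n$ with $\nabla P\neq0$ on $\{P=0\}$. If $n=2$ or $3$, every $u\in L^\infty(\R^n)$ with $P(D)u=0$ lies in the weak-$*$ closed span of the plane waves $e_\xi$ with $\xi\in\R^n$, $P(\xi)=0$. For every $n\geq4$ this fails for the polynomial \eqref{sextic} with $r=3$ and the solution $u=\cos|x'|$.
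\end{corollary}

We follow Domar \cite{Dom71} in regularizing a tangential pseudomeasure by a convolution in coordinates on $M$. The difficulty is to bound the resulting measures uniformly in $PM$, where not even a logarithmic loss is allowed. For this we adapt the decomposition used by Nicola \cite{Nic} for Fourier integral operators on $\mathcal FL^p$, which goes back to Seeger, Sogge and Stein \cite{SSS}. There the gradient of a phase of size $\lambda$ is constant on the fibers of an affine fibration, and the rank of its Hessian is allowed to drop. One cuts the domain into plates of width $\lambda^{-1/2}$ around the fibers, on each of which the phase is linear up to a bounded error.

Our plates are also elongated in the direction in which the Hessian degenerates, which serves as an approximate fiber. Their length in that direction is set by the sublevel sets of a polynomial. The phase need not be almost linear on such a plate. We show instead that a translate of a character $e_\xi|_M$ agrees there with another character, up to a bounded error in the phase.

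\medskip\noindent{\bf Notation.} We write $X\lesssim Y$ for $X\leq CY$, and $X\asymp Y$ for a two-sided bound. Constants may depend on $M$ and on fixed cutoffs, but never on frequencies or scales. We put $d=n-1$. Hypersurfaces are embedded and have no boundary, but need not be closed.

\section{Preliminary results on pseudomeasures and fibrations}

The norms of $A$ and $PM$ are affine invariant. If $T$ is tangential and $g\in C_c^\infty$, then $gT$ is tangential. So smooth synthesis means that $fT=0$ for all $f\in I(M)$ and all tangential $T$.

Let $L$ be an affine subspace and $T\in PM(L)$. After a translation, $\hat T$ is a polynomial in the variables conormal to $L$. Being bounded, it does not depend on them. Thus $T$ is a pseudomeasure on $L$, and $\langle T,f\rangle$ depends only on $f|_L\in A(L)$. It follows that a set of spectral synthesis in $L$ is one in $\R^n$. In particular, points and relatively open subsets of $L$ are sets of spectral synthesis.

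The next lemma is a standard argument of Ditkin type.

\begin{lemma}\label{removal}
Let $T\in PM(M)$ and $f\in I(M)$. Let $V$ be open and $L$ an affine subspace. If $V\cap\supp(fT)\subset L$ and $M\cap L\cap V$ is a set of spectral synthesis, then $fT=0$ in $V$.
\end{lemma}

\begin{proof}
Let $\ell$ be an affine map with zero set $L$, and put $\chi_\epsilon=\chi(\ell/\epsilon)$, where $\chi$ is a test function equal to $1$ near $0$. The $\chi_\epsilon$ are Fourier transforms of measures of bounded total variation. So, for $g\in C_c^\infty(V)$, the family $\chi_\epsilon gT$ has a weak-$*$ cluster point $T_0\in PM(M\cap L\cap V)$ as $\epsilon\to0$. By the hypothesis on the support, $\langle fT,g\rangle=\langle\chi_\epsilon gT,f\rangle$ for every $\epsilon$. Hence $\langle fT,g\rangle=\langle T_0,f\rangle=0$.
\end{proof}

Normal derivatives are controlled by the Beurling--Pollard argument combined with the decomposition of \cite{Nic}. For constant rank see \cite{Mul}.

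\begin{lemma}\label{normal}
Let $M$ be, near $z_0$, the graph $y=\varphi(x)$ of a smooth function. Suppose that $\nabla\varphi$ is constant on the fibers of a smooth submersion $\pi$ into $\R^r$, and that these fibers are pieces of affine planes. If $T\in PM(M)$ and $g\in C_c^\infty$ vanishes on $M$ to an integer order $k>r/2$, then $gT=0$ near $z_0$.
\end{lemma}

\begin{proof}
It suffices to show $\langle T,g\rangle=0$ when $g=(y-\varphi)^kg_1$ is supported near $z_0$. We may multiply $g$ by $\chi((y-\varphi)/\epsilon)$, with $\chi$ as above. Split the product into $O(\epsilon^{-r/2})$ pieces by a partition of unity in $\pi(x)$ at scale $\epsilon^{1/2}$.

For each piece choose Euclidean coordinates $x=(u,w)$ in which a fiber meeting it is $\{u=0\}$. There is an affine function $\ell$ such that $\varphi-\ell$ vanishes to second order on that fiber. In the affine coordinates $(\epsilon^{-1/2}u,\,w,\,(y-\ell)/\epsilon)$, the piece is therefore $\epsilon^k$ times a function in a bounded subset of $C_c^\infty$. Thus $|\langle T,g\rangle|\lesssim\epsilon^{k-r/2}\to0$.
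\end{proof}

The following result is due to Ruzhansky \cite{Ruz}. We include a proof of the form we need. It uses the classical fact that, where the Hessian has constant rank, the level sets of the gradient are locally affine.

\begin{lemma}\label{fibration}
Let $\varphi$ be real-analytic near $0\in\R^d$, with Hessian of generic rank $r\in\{1,2\}$. Then $\nabla\varphi=G\circ\pi$ near $0$, where $\pi$ is an analytic submersion into $\R^r$ whose fibers are pieces of affine planes, and $G$ is analytic of generic rank $r$.
\end{lemma}

\begin{proof}
We may assume $d>r$. Extend $\varphi$ to a complex ball $B$ centred at $0$, and let $K(x)$ be the kernel of the Hessian at the points of rank $r$. By analytic continuation, $\nabla\varphi$ is constant on $(x+K(x))\cap B$. The map $K$ into the Grassmannian is meromorphic. It is therefore holomorphic off an analytic set $N$ of codimension at least $2$, and over each point of $N$ the closure $\Gamma$ of its graph has a fiber of positive dimension. Since $K$ is constant along its own planes, $(0,\Lambda)\in\Gamma$ implies $(x,\Lambda)\in\Gamma$ for all $x\in\Lambda\cap B$.

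Suppose that $0\in N$. The planes $\Lambda$ with $(0,\Lambda)\in\Gamma$ then sweep out a cone of dimension at least $d-r+1\geq d-1$. So one of them contains a point $x_1\in B\setminus N$, and $K(x_1)=\Lambda$. Choose linear coordinates $(u,w)$ with $\Lambda=\{u=0\}$ and $x_1=(0,w_1)$. For small $u$, the plane $K(u,w_1)$ is the graph of a linear map $C(u)$ from $w$-space to $u$-space. Put
\[
\Theta(u,w)=(u+C(u)(w-w_1),\,w),
\]
with $w$ in a ball relatively compact in $\Lambda\cap B$ and containing $0$ and $w_1$. Then $\nabla\varphi\circ\Theta=G(u)$ does not depend on $w$. As $\Theta$ is biholomorphic near $(0,w_1)$, the map $G$ has generic rank $r$.

Whenever $dG(u)$ has rank $r$, the chain rule shows that $\det d\Theta(u,\cdot)$ has no zeros. Since $\det d\Theta(0,w_1)=1$, Hurwitz's theorem gives $\det d\Theta(0,0)\neq0$. Thus $K$ extends holomorphically to $0$, a contradiction.

Hence $0\notin N$. The same construction with $w_1=0$ and real coordinates gives $\pi=u\circ\Theta^{-1}$.
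\end{proof}

\section{Proof of the main results (Theorems \ref{main} and \ref{smooth})}

Both theorems will be reduced to the following statement.

\begin{proposition}\label{key}
Let $M$ be a $C^\infty$ hypersurface, $T\in PM(M)$ tangential and $f\in I(M)$. Then $\supp(fT)$ contains no fold point.
\end{proposition}

Theorem \ref{smooth} follows at once. The set $\supp(fT)$ is compact and countable, and by Lemma \ref{removal} it has no isolated point. So it is empty.

\medskip\noindent{\bf Deduction of Theorem \ref{main}.}
Let $T$ be tangential, $f\in I(M)$ and $\Sigma=\supp(fT)$. We work in a small open set where $M$ is the graph of an analytic function $\varphi$. We may let $r\leq2$ denote the generic rank of its Hessian there. The case $r=0$ is that of a hyperplane. Otherwise we write $\nabla\varphi=G\circ\pi$ as in Lemma \ref{fibration}. As $\varphi$ is affine on each fiber, the fibers lift to pieces of affine planes in $M$.

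It is enough to show that $\Sigma$ meets only countably many fibers. Indeed, if $\Sigma$ is then nonempty, Baire's theorem gives a point of $\Sigma$ near which $\Sigma$ lies in a single fiber. This contradicts Lemma \ref{removal}, applied to the plane containing that fiber.

Suppose $r=1$. The zeros of $G'$ are isolated, and all points over the other values of $\pi$ are fold points of order $1$, with $d'=0$. So $\Sigma$ is empty. By Lemma \ref{normal} with $k=1$, every $T\in PM(M)$ is tangential. Hence, in every dimension, \emph{analytic hypersurfaces of rank at most $1$ are sets of spectral synthesis}.

Suppose $r=2$, and let $Z_0$ be the set where $dG$ has rank less than $2$. Apart from a countable set, $Z_0$ is a countable union of nonsingular analytic arcs, each relatively open in $Z_0$. Let $x$ be a point and $b=\pi(x)$. There are three cases.

\emph{(a) $b\notin Z_0$.} Rotate the coordinates so that $\partial_1^2\varphi(x)\neq0$, and complete $s=G_1$ to a coordinate system $(s,t)$ near $b$ with $t(b)=0$. Writing $G=(s,\tilde G)$, we have $\partial_t\tilde G\neq0$. So $x$ corresponds to a fold point of order $1$.

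\emph{(b) $b$ lies on an arc $\{t=0\}$ along which $G$ is not constant.} After discarding a countable set of points $b$, we may assume that $G$ is an immersion on the arc at $b$. We may also assume that the vector of $2\times2$ minors of $dG$ equals $t^{m-1}$ times a nonvanishing vector, for some $m\geq2$.

The Hessian at $x$ is symmetric of rank one, and its range is the tangent line to the image of the arc. Rotate this line to the first axis. Then $\partial_1^2\varphi(x)\neq0$, and $s=G_1$ and $t$ are coordinates near $b$. Writing $G=(s,\tilde G)$, we see that $\partial_t\tilde G$ is $t^{m-1}$ times a nonvanishing vector. Integration in $t$ shows that $x$ corresponds to a fold point of order $m$.

\emph{(c) $b$ lies on an arc $\{t=0\}$ along which $G$ is constant.} Subtracting an affine function, we may assume that $\varphi$ and $\nabla\varphi$ vanish near $x$ on $Z=\{t\circ\pi=0\}$. After discarding a countable set of points $b$, we have that $G$ equals $t^{k-1}$ times a nonvanishing vector, with $k\geq2$. Then $\varphi=\pm u^k$ near $x$, where $u$ is an analytic defining function of $Z$. Thus $Z$ is locally the whole intersection of $M$ with the hyperplane $L=\{y=0\}$.

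The second fundamental form of $Z$ in $L$ has rank at most $1$. To see this, suppose that $\partial^2u$ is nondegenerate on a $2$-plane tangent to $Z$ at some point. Consider
\[
\partial^2(u^k)=k(k-1)u^{k-2}\,\nabla u\otimes\nabla u+ku^{k-1}\partial^2u
\]
on the span of that plane and the normal. Its determinant is $u^{3k-4}(C+o(1))$, with $C\neq0$, as we approach the point. This contradicts $r=2$.

So $Z$ is a set of spectral synthesis in $L$, and hence in $\R^n$. By (a), $\Sigma\subset Z$ near our point. Lemma \ref{removal} shows that the point is not in $\Sigma$.

Together with Proposition \ref{key}, these cases prove smooth synthesis for $r\leq2$. Now let $T\in PM(M)$ be arbitrary, and let $f_1,f_2\in I(M)$. By Lemma \ref{normal} with $k=2$, the pseudomeasure $gT$ is tangential for each $g\in I(M)\cap C_c^\infty$. Hence $f_1gT=0$ for all such $g$, which says that $f_1T$ is tangential. Therefore $f_2f_1T=0$, and (i) is proved.

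Finally, suppose that the rank is at least $2$ at some point, near which $M$ is a graph $y=\varphi(x)$. By Littman's theorem \cite{Lit}, a smooth density $\mu\geq0$ on $M$ supported near that point satisfies $\hat\mu(\xi)=O(|\xi|^{-1})$. Then $\partial_y\mu\in PM(M)$, and for $\mu\neq0$ it does not annihilate a truncation of $y-\varphi$. This completes (ii).

\medskip\noindent{\bf Deduction of Corollary \ref{pde}.}
Let $M=\{P=0\}$ and write $u=\hat T$ with $T\in PM$, so that $PT=0$. By the Hahn--Banach theorem, $u$ lies in the closed span in question exactly when $T$ annihilates $I(M)$. For $\chi\in C_c^\infty$ the pseudomeasure $\chi T$ is tangential, because test functions vanishing on $M$ are multiples of $P$. If $\chi=1$ near $0$, then $\chi(\cdot/R)f\to f$ in $A$ as $R\to\infty$. So Theorem \ref{main} applies when $n\leq3$.

For $r=3$, the pseudomeasure in the Introduction has Fourier transform $4\pi(\cos|x'|-\sin|x'|/|x'|)$. The second term is an average of plane wave solutions. So $\cos|x'|$ is a bounded solution outside their closed span.

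\medskip\noindent{\bf Proof of Proposition \ref{key}: regularization.}
Use the coordinates of Definition \ref{fold}, and subtract a linear function from $\varphi$ so that $s=0$ at $z_0$. Then $(s,v)$ are coordinates on $M$. The partial Legendre transform $\Phi(s,v)=s\cdot x'-\varphi$ satisfies $\nabla_s\Phi=x'$, and $\partial_s^2\Phi$ is invertible. After changing the signs of $c$ and $W$,
\begin{equation}\label{Phi}
\nabla_v\Phi=c(s)+t^mW(s,t),\qquad t=t(s,v).
\end{equation}
For fixed $s$, the level sets of $t(s,\cdot)$ are pieces of hyperplanes in $\R^{d''}$. If $d'=0$, then $\Phi=-\varphi$ and everything involving $s$ below is to be omitted.

The matrix $\partial_v^2\Phi=\partial_t(t^mW)\otimes\nabla_vt$ is symmetric. Hence
\begin{equation}\label{parallel}
\partial_t(t^mW)\ \text{ is parallel to }\ \nabla_vt .
\end{equation}
In particular $W$ is parallel to $\nabla_vt$ where $t=0$. We rotate $v=(v_1,w)$ and replace $t$ by $t|W_1|^{1/m}$, so that $\partial_{v_1}t\neq0$ and $W_1=\pm1$.

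Fix a small interval $J=[-\epsilon_0,\epsilon_0]$. Then fix $\epsilon_1>0$ so small that $|t(s,v)|\leq\epsilon_0/2$ for $|s|,|v|\leq2\epsilon_1$. Let $\chi$ be a test function supported in $|s|,|v|\leq\epsilon_1/2$ and equal to $1$ near $0$. After multiplying $T$ by a cutoff, we may assume that $\chi=1$ near $\supp T$, and we have to show that $\langle T,f\rangle=0$.

Being tangential, $T$ acts on smooth functions on $M$. For such a function $u$ we put
\[
\|u\|_T=\sup_\xi|\langle T,e_\xi u\rangle| .
\]
This seminorm is unchanged when $u$ is multiplied by a character. By Fourier inversion it is bounded by a constant times the norm of $u$ in $A(\R^d)$, where $u$ is regarded as a function of $x=(x',v)$.

Let $\omega$ be a test function on the unit ball of $\R^d$ with integral $1$. For small $h>0$ put
\[
S_h^\omega u(s,v)=\int\omega(\sigma)\,u(s+h\sigma',v+h\sigma'')\,d\sigma,\qquad\sigma=(\sigma',\sigma'').
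\]
We shall prove that
\begin{equation}\label{goal}
\|S_h^\omega(\chi e_\xi)\|_T\lesssim1\qquad\text{uniformly in $h$ and $\xi\in\R^n$.}
\end{equation}
This suffices. The formula $\langle T_h,g\rangle=\langle T,S_h^\omega(\chi g)\rangle$ defines smooth densities $T_h$ on $M$, which converge to $T$ as distributions. By \eqref{goal} they are bounded in $PM$, so they converge weak-$*$. As $T_h$ is a measure on $M$, we get $\langle T,f\rangle=\lim\langle T_h,f\rangle=0$.

Write $\xi=(\eta',\eta,\lambda)$, so that $e_\xi=e^{i\psi}$ on $M$ with $\psi=\eta'\cdot x'+\eta\cdot v+\lambda\varphi$. Put $\Lambda=|\eta'|+|\lambda|$. The function $\psi(\cdot+h\sigma)-\psi$ is a constant plus $\Lambda h$ times a function bounded in $C^\infty$. Hence
\[
\|(ae^{i\psi})(\cdot+h\sigma)\|_T\lesssim(1+\Lambda h)^{d+1}
\]
for amplitudes $a$ bounded in $C^\infty$ and supported in $\supp\chi$. This proves \eqref{goal} when $\Lambda h\lesssim1$. If $\Lambda h\geq1$ and $|\eta'|\geq\epsilon_1|\lambda|$, then $|\nabla_s\psi|\gtrsim\Lambda$ on $\supp\chi$. Each integration by parts in $\sigma'$ gains a factor $(\Lambda h)^{-1}$, and \eqref{goal} follows again.

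We may therefore assume that $\eta'=-\lambda s_0$ with $|s_0|<\epsilon_1$, and that $|\lambda|h\geq1$. We take $\lambda>0$, the other sign being identical. Then
\begin{equation}\label{psi}
\psi=\eta\cdot v-\lambda\Phi(s_0,v)+\lambda q(s_0;s,v),\qquad\nabla_s\psi=\lambda\,\partial_s^2\Phi\,(s-s_0),
\end{equation}
where
\[
q(s_0;s,v)=\Phi(s_0,v)-\Phi(s,v)-(s_0-s)\cdot\nabla_s\Phi(s,v)
\]
is a quadratic form in $s-s_0$ with coefficients smooth in $(s_0,s,v)$.

\medskip\noindent{\bf Slabs and plates.}
Let $t_0\in J$ and $0<\delta\leq2\epsilon_0$. Write the hyperplane $\{t(s_0,\cdot)=t_0\}$ as $\{\tau=0\}$, where $\tau$ is $v_1$ minus an affine function of $w$. We use $(\tau,w)$ as coordinates, so that $\partial_\tau=\partial_{v_1}$ and $\partial_w$ is tangent to the hyperplane. We write $u\in\cS(\rho,\delta)$ if
\[
|\partial_s^\alpha\partial_\tau^k\partial_w^\gamma u|\lesssim\rho^{-|\alpha|}\delta^{-k}\qquad\text{for all }\alpha,k,\gamma
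\]
on the region under consideration. This region always lies in the slab $|\tau|\lesssim\delta$ and in our fixed neighborhood. For functions of $v$ alone we write $\cS(\delta)$, and $\Aff$ denotes the affine functions of $v$.

Put $\Delta=(|t_0|+\delta)^{m-1}\delta$. In the Appendix we prove that
\begin{align}
\nabla_v\Phi(s_0,\cdot)&\in\mathrm{const}+\Delta\,\cS(\delta),\label{A1}\\
\Phi(s_0,\cdot)&\in\Aff+\Delta\delta\,\cS(\delta),\label{A2}\\
\nabla_s\Phi(s',\cdot)&\in\Aff+\Delta\,\cS(\delta)\qquad\text{if }|s'-s_0|\leq\delta.\label{A3}
\end{align}
We also prove there the following bound for a function living on a plate.

\begin{lemma}\label{plate}
Let $K\geq1$ and $0<\rho\lesssim1$, and suppose that $\nabla_s\Phi(s_1,\cdot)\in\Aff+K\rho\,\cS(\delta)$. Let $u$ be supported in $|s-s_1|\lesssim K\rho$, $|\tau|\lesssim\delta$, within our neighborhood. Assume that $|\partial_s^\alpha\partial_\tau^k\partial_w^\gamma u|\lesssim K\rho^{-|\alpha|}\delta^{-k}$ for derivatives of order at most $d+1$. Then $\|u\|_T\lesssim K^C$, where $C$ depends only on $d$.
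\end{lemma}

\medskip\noindent{\bf The decomposition.}
Put $\rho=\max\{(\lambda h)^{-1},\lambda^{-1/2}\}$ and $\rho_i=2^i\rho$. Since $\lambda h\geq1$ and $h\leq1$,
\begin{equation}\label{rho}
\rho\leq1,\qquad\lambda\rho h\geq1,\qquad1\leq\lambda\rho^2\leq h^{-1}.
\end{equation}
By \eqref{Phi} and the normalization $W_1=\pm1$, we have
\[
h\,\partial_{v_1}\big(\eta\cdot v-\lambda\Phi(s_0,v)\big)=p(t(s_0,v)),\qquad p(t)=\mathrm{const}\mp\lambda h\,t^m .
\]
Let $1=\sum_{j\geq0}\beta_j$ be a standard even dyadic partition of unity on $\R$. Here $\beta_0$ is supported in $[-2,2]$, and $\beta_j$ is supported where $2^{j-1}\leq|\cdot|\leq2^{j+1}$ for $j\geq1$. For each $j$, let $I$ run over the components of $\{t\in J:|p(t)|<2^{j+2}\}$. There are at most $m+1$ of them. Then $\chi$ is the finite sum of the smooth functions
\[
a_{i,j,I}=\chi\cdot\beta_i(|s-s_0|/\rho)\cdot\big(\mathbf 1_I\,\beta_j\circ p\big)(t(s_0,v)),\qquad i,j\geq0 .
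\]
We discard those that vanish identically, so that $\rho_i\lesssim1$.

Fix one piece, put $\delta=|I|$, and choose $t_0\in I$. Markov's inequality for polynomials gives $\sup_I|p'|\lesssim2^j/\delta$, that is,
\begin{equation}\label{markov}
\lambda h\Delta\lesssim2^j .
\end{equation}
By \eqref{A1} we get $p(t(s_0,\cdot))\in2^j\cS(\delta)$, and so $a_{i,j,I}\in\cS(\rho_i,\delta)$. Set
\[
\kappa=2^i\big(1+2^j\min\{1,\delta/h\}\big).
\]
We claim that, for every $N$, the function $S_h^\omega(a_{i,j,I}e^{i\psi})$ is a sum of $O_N(1)$ terms
\begin{equation}\label{terms}
\kappa^{-N}S_h^{\omega'}(ae^{i\psi}),\qquad a\in\cS(\rho_i,\delta),\quad\supp a\subset\supp a_{i,j,I},
\end{equation}
where $\omega'$ is a derivative of $\omega$.

If $i\geq1$, then by \eqref{psi} the vector $\nabla_s\psi/(\lambda\rho_i)$ lies in $\cS(\rho_i,\delta)$ and is bounded below on the support. By \eqref{rho}, each integration by parts in $\sigma'$ gains
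\[
(\lambda\rho_i)^{-1}(h^{-1}+\rho_i^{-1})\lesssim2^{-i}.
\]
This proves the claim if $2^j\leq C_04^i$, where $C_0$ is a large constant. Otherwise, we note from \eqref{psi} and \eqref{rho} that
\[
h\,\partial_{v_1}\psi\in p(t(s_0,\cdot))+4^i\cS(\rho_i,\delta).
\]
So $2^{-j}h\,\partial_{v_1}\psi$ lies in $\cS(\rho_i,\delta)$ and is bounded below on the support. Each further integration by parts in the $v_1$ direction gains $2^{-j}\max\{1,h/\delta\}$. We perform these when that factor is less than $1$, and the claim follows.

From now on $C$ denotes exponents that depend only on $d$, and in particular not on $N$.

\medskip\noindent{\bf Summing the pieces with $\delta\geq h$.}
Here $\kappa\asymp2^{i+j}$. We estimate each translate $(ae^{i\psi})(\cdot+h\sigma)$, $|\sigma|\leq1$, separately. Put $s_1=s_0-h\sigma'$. Let $\psi_1$ be given by \eqref{psi} with $s_1$ in place of $s_0$, so that $e^{i\psi_1}$ is again a character restricted to $M$. Up to a constant, $\psi(\cdot+h\sigma)-\psi_1$ is the sum of
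\begin{align*}
E_1&=-\lambda\big(\Phi(s_0,v+h\sigma'')-\Phi(s_0,v)\big),\\
E_2&=-\lambda\big(\Phi(s_0,v)-\Phi(s_1,v)\big),\\
E_3&=\lambda\big(q(s_0;s+h\sigma',v+h\sigma'')-q(s_1;s,v)\big).
\end{align*}
The translated amplitude is supported in $|s-s_1|\lesssim\rho_i$, $|\tau|\lesssim\delta$, because $h\leq\delta$. We estimate the three terms on this region.

By the fundamental theorem of calculus, \eqref{A1}, \eqref{A3} and \eqref{markov},
\[
E_1+E_2\in\Aff+2^j\cS(\delta).
\]
Since $s+h\sigma'-s_0=s-s_1$, the term $E_3$ is a quadratic form in $s-s_1$ whose coefficients are $O(\lambda h)$ in $C^\infty$. By \eqref{rho}, $E_3\in4^i\cS(\rho_i,\delta)$.

Thus the translate is a character times a function $u$ that satisfies the hypotheses of Lemma \ref{plate} at the scales $\rho_i,\delta$, with $K=\kappa^C$. The hypothesis on $\nabla_s\Phi(s_1,\cdot)$ follows from \eqref{A3}, since $\Delta\lesssim2^j/(\lambda h)\leq2^j\rho$. Integrating in $\sigma$, we find that each term \eqref{terms} has seminorm $O(\kappa^{C-N})$. For $N$ large these bounds have a bounded sum over $i$, $j$ and $I$.

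\medskip\noindent{\bf Summing the pieces with $\delta<h$.}
Such an interval $I$ meets $[-\epsilon_0/2,\epsilon_0/2]$, so for small $h$ it does not reach the boundary of $J$. Hence $|p|=2^{j+2}$ at its endpoints, while $|p|\leq2^{j+1}$ at some point of $I$. This has two consequences.

First, $1\lesssim\delta\sup_J|p'|\lesssim\lambda h^2$, so that
\begin{equation}\label{short}
\rho\asymp\lambda^{-1/2}\lesssim h .
\end{equation}
Second, $|p'/p|\gtrsim1/\delta$ somewhere on $I$, so $I$ lies within $O(h)$ of one of the $m$ complex zeros of $p$. The sets $F_{j,I}=\{t\in I:p(t)\in\supp\beta_j\}$ have bounded overlap. Therefore
\begin{equation}\label{measure}
\sum_{j,I:\ |I|<h}|F_{j,I}|\lesssim h .
\end{equation}

By \eqref{psi}, \eqref{A2}, \eqref{markov} and \eqref{short}, on the support of $a$ we have
\[
\psi\in\Aff+2^j(\delta/h)\,\cS(\delta)+4^i\cS(\rho_i,\delta).
\]
Let $\nu\cdot w$ be the part of the affine term that is linear in $w$, in the coordinates $(\tau,w)$. Then $u_0=e^{-i\nu\cdot w}ae^{i\psi}$ satisfies $|\partial_w^\gamma u_0|\lesssim\kappa^{2|\gamma|}$. With $\sigma_w$ the $w$-component of $\sigma$, consider
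\[
u=e^{-i\nu\cdot w}S_h^{\omega'}(ae^{i\psi})=\int\omega'(\sigma)\,e^{ih\nu\cdot\sigma_w}\,u_0(\cdot+h\sigma)\,d\sigma .
\]
We let $\partial_w$ act on $u_0$, and we transfer $\partial_s$ and $\partial_\tau$ to $\omega'$, at the cost of $h^{-1}$ each. Since $|\partial_{v_1}t|\asymp1$, the integrand is supported in a set of $\sigma$ of measure $O(|F_{j,I}|/h)$. Hence
\[
|\partial_s^\alpha\partial_\tau^k\partial_w^\gamma u|\lesssim\frac{|F_{j,I}|}{h}\,\kappa^{2|\gamma|}\,h^{-|\alpha|-k}.
\]
By \eqref{short}, $u$ is supported in $|s-s_0|\lesssim2^ih$, $|\tau|\lesssim h$. Also, \eqref{A3} with $h$ in place of $\delta$ gives $\nabla_s\Phi(s_0,\cdot)\in\Aff+h\,\cS(h)$. Lemma \ref{plate}, with both scales equal to $h$, now yields $\|u\|_T\lesssim\kappa^C|F_{j,I}|/h$.

For $N$ large, each term \eqref{terms} thus has seminorm $O(2^{-i}|F_{j,I}|/h)$. By \eqref{measure} these bounds have a bounded sum. This establishes \eqref{goal}, and with it Proposition \ref{key} and the two theorems.

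\section*{Appendix}

It remains to prove \eqref{A1}--\eqref{A3} and Lemma \ref{plate}. Put $t_*=|t_0|+\delta$.

The function $t(s_0,v)-t_0$ is $\tau$ times a smooth function. Hence on the slab
\[
t(s_0,\cdot)-t_0\in\delta\,\cS(\delta),\qquad t_\theta:=t_0+\theta\big(t(s_0,\cdot)-t_0\big)\in t_*\,\cS(\delta)
\]
for $0\leq\theta\leq1$. Write $\partial_t(t^mW)=t^{m-1}\tilde W$ with $\tilde W$ smooth. By \eqref{Phi}, the difference between $\nabla_v\Phi(s_0,v)$ and its constant value on $\{\tau=0\}$ is
\[
\big(t(s_0,v)-t_0\big)\int_0^1t_\theta^{m-1}\,\tilde W(s_0,t_\theta)\,d\theta .
\]
This gives \eqref{A1}. The function $\Phi(s_0,\cdot)$ is affine on $\{\tau=0\}$, so integrating \eqref{A1} in $\tau$ gives \eqref{A2}.

For \eqref{A3}, let $L'=\{t(s',\cdot)=t_0\}$. The coefficients of $L'$ differ by $O(\delta)$ from those of $\{\tau=0\}$. The two hyperplanes therefore define comparable slabs and the same class $\cS(\delta)$, and we may use coordinates adapted to $L'$. Fix an index $l$ and put
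\[
Y(v)=\partial_{s_l}\Phi(s',v)-\partial_{s_l}c(s')\cdot v .
\]
Differentiating \eqref{Phi}, we obtain, with $t=t(s',v)$,
\[
\nabla_vY=t^m(\partial_{s_l}W)(s',t)+(\partial_{s_l}t)\,\partial_t(t^mW)(s',t).
\]
On $L'$ the first term is constant, and by \eqref{parallel} the second is normal to $L'$. Hence $Y$ is affine on $L'$. Moreover $\partial_{v_1}Y$ is $t^{m-1}$ times a smooth function, so it belongs to $t_*^{m-1}\cS(\delta)$. Integration in $v_1$, starting from $L'$, proves \eqref{A3}.

Finally we prove Lemma \ref{plate}. Let $\ell(v)$ be the affine function in its hypothesis, and put $U=(s-s_1)/\rho$ and $X=(x'-\ell(v))/\rho$. Since $x'=\nabla_s\Phi(s,v)$,
\[
X=\frac{\nabla_s\Phi(s_1,v)-\ell(v)}{\rho}+\Big(\int_0^1\partial_s^2\Phi(s_1+\theta\rho U,v)\,d\theta\Big)U .
\]
On the support of $u$, the function $X$ and its derivatives with respect to $(U,\tau/\delta,w)$ are $O(K)$. The matrix $\partial X/\partial U=\partial_s^2\Phi$ has a bounded inverse. So the diffeomorphism $(U,\tau/\delta,w)\mapsto(X,\tau/\delta,w)$ has an inverse whose derivatives of order at most $d+1$ are $O(K^C)$.

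As a function of $(X,\tau/\delta,w)$, then, $u$ is supported in a ball of radius $O(K)$ and has $C^{d+1}$ norm $O(K^C)$. These variables are affine coordinates for $x\in\R^d$. Hence $\|u\|_{A(\R^d)}\lesssim K^C$ after increasing $C$, and the lemma follows.

\end{document}
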